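# Threshold Degree $n/2$ and Optimal Discrepancy at the Edge of AC⁰

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sherstov and Wu proved that for every $\epsilon>0$, the class AC⁰ contains functions with threshold degree $\Omega(n^{1-\epsilon})$ and sign-rank $\exp(\Omega(n^{1-\epsilon}))$. The depth of their circuits grows as $1/\epsilon$. We show that the loss in the exponent disappears at depth $O(\log\log\log n)$, and that one then obtains the leading constant $1/2$. Specifically, polynomial-size circuits of that depth achieve threshold degree $n/2-o(n)$, sign-rank $2^{n/2-o(n)}$, and discrepancy $2^{-n/2+o(n)}$. The first bound matches the threshold degree of a random function, and the second matches Forster's bound for inner product. The third is the best possible for any function, up to the $o(n)$ term.

For every fixed $\epsilon>0$, the same functions have constant-depth circuits of size $\exp(O(\log^{1+\epsilon}n))$. Within AC⁰ proper, we obtain threshold degree $\Omega(n^{1-\epsilon})$ and sign-rank $\exp(\Omega(n^{1-\epsilon}))$ at depth $O(\log\log(1/\epsilon))$, with a polynomial size bound independent of $\epsilon$.

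## 1. Introduction

The *threshold degree* $\deg_\pm(f)$ of a function $f\colon\{0,1\}^n\to\{0,1\}$ is the least degree of a real polynomial $p$ with $\operatorname{sgn}p=(-1)^f$. The *sign-rank* $\operatorname{rk}_\pm(F)$ of a function $F\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is the least rank of a real matrix with sign pattern $[(-1)^{F(x,y)}]$. Upper bounds on these quantities give distribution-free learning algorithms [KS04]. Lower bounds give lower bounds for threshold circuits and for communication with unbounded error [PS86, RS10].

The central question about them is how hard a shallow circuit of $\wedge,\vee,\neg$ gates can be. Such a circuit is very far from a random function or from inner product when errors on a small fraction of inputs are allowed. We show that for sign-representation, the distinction all but vanishes once the circuit is slightly more powerful than AC⁰.

Call a family of functions in $O(n)$ variables *shallow* if, for every integer $k\ge1$, it has circuits of

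$$\text{depth } O(k)\qquad\text{and size}\qquad \exp\!\Big(O\big((\log n)^{1+2^{-k}}\big)\Big), \tag{1.1}$$

with implied constants independent of $k$ and $n$. Taking $k=\lceil\log\log\log n\rceil$ gives **polynomial size and depth $O(\log\log\log n)$**. Taking $k$ constant gives **constant depth and size $\exp(O(\log^{1+\epsilon}n))$** for any fixed $\epsilon>0$.

### 1.1. Threshold degree

Minsky and Papert [MP69] gave a CNF formula with threshold degree $\Omega(n^{1/3})$. A long line of work, summarized in Table 1, led to the bound $\tilde\Omega(n^{1-2/(k+1)})$ of Sherstov and Wu [SW19] for any fixed depth $k$. They noted that nothing known excludes linear threshold degree for AC⁰. Even if read for growing $k$, their bound is not within a polylogarithmic factor of linear until $k=\Omega(\log n/\log\log n)$. At that depth, polynomial-size circuits already compute parity.

| Depth | Size | Threshold degree | Reference |
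|---|---|---|---|
| $2$ | polynomial | $\Omega(n^{1/3})$ | [MP69] |
| $4$ | polynomial | $\Omega(\sqrt n)$ | [She15] |
| $3$ | polynomial | $\tilde\Omega(\sqrt n)$ | [BT19] |
| $O(1/\epsilon)$ | polynomial | $\Omega(n^{1-\epsilon})$ | [SW19] |
| $O(\log n/\log\log n)$ | polynomial | $n$ | parity |
| $O(\log\log(1/\epsilon))$ | $n^{C}$, $C$ absolute | $\Omega(n^{1-\epsilon})$ | This paper |
| $O(\log(1/\epsilon))$ | $\exp(O(\log^{1+\epsilon}n))$ | $n/2-o(n)$ | This paper |
| $O(\log\log\log n)$ | polynomial | $n/2-o(n)$ | This paper |

*Table 1. Lower bounds on the threshold degree of small-depth circuits.*

**Theorem 1.1.** *There is a shallow family of functions $F_n\colon\{0,1\}^n\to\{0,1\}$ such that for all large $n$,*
$$\deg_\pm(F_n)\ \ge\ \frac n2-\frac n{\log n}.$$

For comparison, almost all Boolean functions have threshold degree $(\frac12\pm o(1))n$; see [OS08]. Theorem 1.1 also bounds approximate degree from below, for every error parameter smaller than $1/2$.

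### 1.2. Sign-rank and discrepancy

Razborov and Sherstov [RS10] proved that AC⁰ has sign-rank $\exp(\Omega(n^{1/3}))$. Bun and Thaler [BT19] raised this to $\exp(\tilde\Omega(\sqrt n))$ and obtained discrepancy $\exp(-\Omega(n^{1-\epsilon}))$. Sherstov and Wu [SW19] then reached sign-rank $\exp(\Omega(n^{1-\epsilon}))$. We prove the following.

**Theorem 1.2.** *There is a shallow family of functions $G_n\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ such that for all large $n$,*
$$\operatorname{rk}_\pm(G_n)\ge 2^{\,n/2-n/\log n},\qquad \operatorname{disc}(G_n)\le 2^{-n/2+n/\log n}.$$

Every function on this domain has discrepancy at least $2^{-n/2-3}$ (Section 2.2), so the constant $1/2$ in the second bound is optimal. The first bound matches, up to the lower-order term, Forster's bound of $2^{n/2}$ for inner product [For02].

### 1.3. Circuits of fixed polynomial size

Stopping the construction early gives a result about AC⁰ itself. It reduces the depth in [SW19] from $O(1/\epsilon)$ to $O(\log\log(1/\epsilon))$.

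**Theorem 1.3.** *There is an absolute constant $C$ with the following property. For every $0<\epsilon\le1/4$, there are circuits of depth $O(\log\log(1/\epsilon))$ and size $O(n^C)$ with threshold degree $\Omega(n^{1-\epsilon})$. There are also such circuits with sign-rank $\exp(\Omega(n^{1-\epsilon}))$.*

We do not obtain a linear lower bound with polynomial size and constant depth simultaneously, and that question remains open. Theorem 1.1 shows that a proof of an $o(n)$ upper bound for AC⁰ would have to fail at depth $O(\log\log\log n)$, and also at size $\exp(O(\log^{1+\epsilon}n))$. Unlike the circuits of [SW19], ours are obtained by the probabilistic method. We have not tried to optimize the constants hidden in (1.1).

### 1.4. Communication complexity and secret sharing

Communication complexity with unbounded error satisfies $\operatorname{UPP}(G)\ge\log\operatorname{rk}_\pm(G)$ [PS86]. With weakly unbounded error, $\operatorname{PP}(G)\ge\log(1/\operatorname{disc}(G))$; see [SW19, Section 2.8]. Constant-depth circuits of quasipolynomial size define problems in the communication polynomial hierarchy [BFS86]. Theorem 1.2 therefore gives the following.

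**Corollary 1.4.** *The communication polynomial hierarchy contains a problem on $n+n$ bits whose UPP and PP complexities are both at least $n/2-o(n)$.*

Bogdanov, Ishai, Viola, and Williamson [BIVW16] observed that dual polynomials are secret sharing schemes. Conditioning a dual witness for Theorem 1.1 on the value of $F_n$ gives the following.

**Corollary 1.5.** *A bit can be shared among $n$ parties, with one-bit shares, so that any set of fewer than $n/2-n/\log n$ shares is independent of the secret, while a shallow function of all the shares recovers it with probability $1$.*

### 1.5. Previous approaches

Block composition multiplies approximate degrees [She13, PP26], and it also multiplies the numbers of variables. By itself it therefore cannot improve the exponent. Bun and Thaler [BT17] overcame this by composing with a gadget whose dual polynomial is concentrated on sparse inputs, and then compressing the sparse input. Iterating this step gives approximate degree $n^{1-\epsilon}$. They also observed that their circuits can be flattened to DNF formulas of quasipolynomial size. Sherstov [She22] later achieved approximate degree $n^{1-\epsilon}$ with DNF formulas of constant width.

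For threshold degree, the dual object must have the correct sign everywhere. Sherstov and Wu [SW19] arranged this by using the Minsky–Papert function as the gadget. Each of their steps increases the degree and the number of variables by about the same factor. The ratio between the two does not decrease, and this is the source of the exponent $1-\Theta(1/k)$.

### 1.6. Our approach

We keep the outline of Bun and Thaler: hide, then compress, then repeat. Our amplification step has three properties that must hold together.

*It multiplies the length by a constant and the degree by a polynomial.* We work with symbols from a large alphabet. A symbol is split into two additive shares, as in the $k$-sum problem [BŠ13]. Occasionally both shares are repeated many times. A two-share statistic then grows quadratically in the number of copies, so rare events of small expected weight suffice to cancel it. The probabilities come from the familiar dual polynomial for OR, supported on squares [Špa08]. The copies are stored in a hash table in the manner of a Bloom filter [Blo70]. After $O(\log\log n)$ steps, the degree is within a polylogarithmic factor of the length.

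*It is decoded by a small DNF formula of constant width.* Such a formula cannot check that a decoded value is unique, so it outputs a list of candidates. Lists can grow quickly under iteration. We measure a list by the size of two sets whose sumset covers it, and show that one decoding step increases the total measure by only a constant factor. The formulas become smaller at each step, so ever longer runs of steps can be merged into one DNF formula. This produces the triple logarithm.

*It preserves a quantitative form of threshold degree.* We do not maintain a dual polynomial. We maintain an inequality: the norm of a low-degree polynomial is bounded in terms of its worst sign error. This inequality tolerates exponentially small failures of privacy and of decoding. Its proof uses interpolation from a Hamming ball, which plays the role of the corrector of Razborov and Sherstov [RS10]. At the end, duality converts it into the smooth threshold degree of [SW19].

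Finally, sparse random linear and bilinear maps remove the polylogarithmic factor and give the constant $1/2$. Sparse linear maps are a standard way to generate bounded independence [Sie04], and related coding ideas appear in secret sharing for AC⁰ [CIL17].

## 2. Preliminaries

### 2.1. General

Logarithms are to base $2$, and $[N]=\{1,\dots,N\}$. We write $\mathbf I[\cdot]$ for the Iverson bracket and $(x)_j=x(x-1)\cdots(x-j+1)$. For $A,A'\subseteq\mathbb Z_q$, the sumset is $A+A'$.

For a finite alphabet $\Sigma$, the *degree* of $p\colon\Sigma^N\to\mathbb R$ is the least $D$ such that $p$ is a sum of functions that each depend on at most $D$ coordinates. For $\Sigma=\{0,1\}$ this is the usual degree.

We use the Chernoff bound in the form $\Pr[S\ge s]\le(e\mu/s)^s$, where $S$ is a sum of independent indicators with mean at most $\mu$. We also use Hoeffding's inequality and McDiarmid's inequality [McD89]. The latter states that if changing any one of $N$ independent variables changes $S$ by at most $c$, then $\Pr[S\ge\mathbf E S+t]\le\exp(-2t^2/(Nc^2))$.

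We need two facts about circuits. First, the parity of $\log^c n$ bits has circuits of size $n^{O(1)}$ and depth $O(c)$. The second fact is due to Ajtai [Ajt83].

**Fact 2.1.** *There are constant-depth polynomial-size circuits $\operatorname{AM}_m$ on $m$ bits that output $0$ on inputs of weight at most $m/4$ and output $1$ on inputs of weight at least $3m/4$.*

### 2.2. Threshold degree, sign-rank, and discrepancy

For $\psi\colon\{0,1\}^n\to\mathbb R$, let $\operatorname{orth}\psi$ be the least degree of a polynomial $p$ with $\langle\psi,p\rangle\ne0$. Write $\psi=\sum_U\hat\psi(U)\chi_U$ for the Fourier expansion. Then $\operatorname{orth}\psi=\min\{|U|:\hat\psi(U)\neq0\}$, and $|\hat\psi(U)|\le2^{-n}\|\psi\|_1$.

If $\psi\not\equiv0$ and $(-1)^f\psi\ge0$, then $\deg_\pm(f)\ge\operatorname{orth}\psi$. Indeed, a sign-representing polynomial has positive inner product with $\psi$.

**Fact 2.2** (Forster et al. [FKL+01, Theorem 3]). *Let $\Phi$ be a real $M\times M$ matrix without zero entries, and let $\|\Phi\|$ be its spectral norm. Every matrix with the same sign pattern as $\Phi$ has rank at least $M\min_{x,y}|\Phi_{xy}|/\|\Phi\|$.*

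The *discrepancy* of $G\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ is
$$\operatorname{disc}(G)=\min_P\max_{S,T}\Big|\sum_{x\in S,\,y\in T}(-1)^{G(x,y)}P(x,y)\Big|,$$
where $P$ ranges over probability distributions.

It is always at least $2^{-n/2-3}$. To see this, multiply the columns of $(-1)^GP$ by random signs. By the Khintchine and Cauchy–Schwarz inequalities, the absolute values of the row sums add up to at least $2^{-n/2}/\sqrt2$ in expectation. Fix such column signs, choose row signs to match the row sums, and take the best of the four resulting rectangles.

## 3. Auxiliary results

Throughout Sections 3 and 4, the integer $m$ is larger than a suitable absolute constant.

### 3.1. Interpolation and noise

For $x\in\Sigma^N$, let $\operatorname{noise}(x)$ be the random string obtained by independently replacing each coordinate, with probability $1/N$, by a uniformly random symbol.

**Lemma 3.1.** *Let $2\le N\le m^2$, $|\Sigma|\le m$, and $D\geq1$. Let $p\colon\Sigma^N\to\mathbb R$ have degree at most $D$. Then:*

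(i) *$p=\sum_{|U|\le D}p_U$, where $p_U$ depends only on the coordinates in $U$ and $\sum_U\|p_U\|_\infty\le m^{3D}\|p\|_\infty$;*

(ii) *$\|p\|_\infty\le m^{6D}\,\mathbf E|p(\operatorname{noise}(x))|$ for every $x\in\Sigma^N$.*

*Proof.* Fix $x$. Let $y^V$ be the string that agrees with $y$ on $V$ and with $x$ elsewhere, and put
$$p_U(y)=\sum_{V\subseteq U}(-1)^{|U\setminus V|}p(y^V).$$
Möbius inversion gives $p=\sum_Up_U$. If $|U|>D$, then $p_U=0$, since this is so for each summand of $p$ that depends on at most $D$ coordinates.

Let $M$ be the maximum of $|p|$ on the Hamming ball of radius $D$ around $x$. Then $\sum_U\|p_U\|_\infty\le(2N+2)^DM$, which proves (i). Each point of the ball equals $\operatorname{noise}(x)$ with probability at least $\frac14(N|\Sigma|)^{-D}$. Hence $M\le4(N|\Sigma|)^D\,\mathbf E|p(\operatorname{noise}(x))|$, and (ii) follows. ∎

### 3.2. A gadget that hides one symbol

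Let $w\ge64$ and $2\le q\le w^{12}$ be integers, and put $R=w^{19}$. A *probe* is a triple $(\ell,s,r)\in\{1,2\}\times\mathbb Z_q\times[R]$. We call $\ell$ its *side* and $s$ its *share*.

**Lemma 3.2.** *There is a randomized procedure that, given $a\in\mathbb Z_q$, selects shares $s_1,s_2\in\mathbb Z_q$, an integer $\tau\ge1$, and a set $S$ of probes, with the following properties.*

(i) *For each side $\ell$, the set $S$ has exactly $\tau$ probes on that side, all with share $s_\ell$. If $\tau=1$, then $s_1+s_2=a$.*

(ii) *Always $\tau\le2w^{16}$, and $\mathbf E[\tau\,\mathbf I[\tau>1]]\le5/w^2$.*

(iii) *For each $\ell$, the distribution of the part of $S$ on side $\ell$ does not depend on $a$.*

(iv) *Let $Q$ be a set that has at most $w^2$ probes with any given side and share. Then the distributions of $S\cap Q$ for any two inputs are within $\ell_1$ distance $2^{-w}$.*

*Proof.* For $i=0,1,\dots,w$, put $\tau_i=1+w^{14}i^2$. Put $c_0=1$ and
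$$c_i=2(-1)^i\binom{2w}{w+i}\Big/\binom{2w}{w}\qquad(i\ge1).$$
Then $|c_i|\le2$. If $P$ is a polynomial of degree less than $w$, then $P(1+w^{14}x^2)$ is even and has degree less than $2w$. Its central difference of order $2w$ vanishes, which means that
$$\sum_{i=0}^wc_iP(\tau_i)=0.\tag{3.1}$$

Define a probability distribution on $\{0,\dots,w\}\times\mathbb Z_q$ by
$$\pi(i,e)=\alpha\cdot\frac{2\,\mathbf I[i\ge1]+c_i\,\mathbf I[e=0]}{\tau_i^2},$$
where $\alpha$ is the normalizing factor. We have $\alpha=\pi(0,0)\le1$.

The procedure is as follows. Sample $(i,e)\sim\pi$ and put $\tau=\tau_i$. Choose $(s_1,s_2)$ uniformly subject to $s_1+s_2=a+e$. For each side $\ell$ independently, choose a uniformly random set of $\tau$ elements $r\in[R]$, and put the probes $(\ell,s_\ell,r)$ in $S$.

Property (i) holds because $i=0$ forces $e=0$. For (ii),
$$\mathbf E[\tau\,\mathbf I[\tau>1]]\le\sum_{i\ge1}\frac{2q+2}{w^{14}i^2}\le\frac5{w^2}.$$
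Property (iii) holds because each $s_\ell$ is uniform and independent of $\tau$.

For (iv), we first show that $\Pr[J\subseteq S]$ does not depend on $a$ when $|J|\le w$. This follows from (iii) if $J$ lies on one side. The probability is zero if $J$ uses two shares on the same side. In the remaining case, $J$ has $j_\ell\ge1$ probes on side $\ell$, all with some share $\sigma_\ell$, and
$$\Pr[J\subseteq S]=\frac1q\sum_{i=0}^w\pi(i,\sigma_1+\sigma_2-a)\,\frac{(\tau_i)_{j_1}(\tau_i)_{j_2}}{(R)_{j_1}(R)_{j_2}}.$$
The part of this sum that depends on $a$ is a multiple of $\sum_ic_i(\tau_i)_{j_1}(\tau_i)_{j_2}/\tau_i^2$. It vanishes by (3.1), because $(x)_{j_1}(x)_{j_2}/x^2$ is a polynomial of degree less than $w$.

Now let $H$ be any function on subsets of $Q$ with $|H|\le1$. By Möbius inversion, $H(S\cap Q)=\sum_{J\subseteq S\cap Q}h_J$ for some coefficients with $|h_J|\le2^{|J|}$. The terms with $|J|\le w$ have the same expectation for all inputs.

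For the remaining terms, condition on $\tau,s_1,s_2$. At most $2w^2$ probes of $Q$ can then lie in $S$, and any $j$ of them do so with probability at most $(\tau/R)^j$. The expected number of $j$-element subsets of $S\cap Q$ is thus at most $(2w^2\tau/R)^j\le(4/w)^j$. So the expectations of $H(S\cap Q)$ for two inputs differ by at most $2\sum_{j>w}(8/w)^j\le2^{-w}$. ∎

## 4. The threshold degree of shallow circuits

Sections 4.1–4.3 construct and analyze one amplification step. Section 4.4 iterates it, Section 4.5 bounds the resulting circuit, and Section 4.6 proves Theorem 1.1.

For the single step, fix positive integers $w,N,q,q',d,D,E$ such that $w$ divides $N$ and
$$\begin{gathered}
(\log m)^{10^4}\le w\le m^{1/128},\qquad m\le N\le m^2/1024,\qquad w^6\le q,q'\le w^{12},\\
D\le\sqrt w\,d,\qquad D\le N/w^{127},\qquad N/w\le E\le N.
\end{gathered}\tag{4.1}$$
The step encodes strings in $\mathbb Z_q^N$ by strings in $\mathbb Z_{q'}^{N'}$, where $N'=1024N$.

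### 4.1. Encoding and decoding

Divide the $N'$ new coordinates into two *tables*, numbered $1$ and $2$. Divide each table into $B=512N/w$ *buckets* of $w$ coordinates. A *cell* is a pair $(\beta,v)$, where $\beta$ is a bucket and $v\in\mathbb Z_{q'}\setminus\{0\}$.

Each index $j\in[N]$ has its own copy of the probes of Section 3.2, written $(j,\ell,s,r)$. A *layout* assigns to each probe on side $\ell$ a sequence of $64$ cells in table $\ell$. A probe *meets* the buckets of its cells.

**Encoding.** Given $z\in\mathbb Z_q^N$, run the procedure of Lemma 3.2 independently on each $z_j$. Denote the outcomes by $s_{j,1},s_{j,2},\tau_j,S_j$, and call the probes in the sets $S_j$ *planted*. From here on, $\tau_j$ refers to the outcome for index $j$.

Each planted probe sends a copy of $v$ to $\beta$, for each of its $64$ cells $(\beta,v)$. A bucket that receives at most $w$ copies lists them in sorted order, padded with zeros. Any other bucket is *overfull* and is filled with zeros. The resulting string is $x=\operatorname{Enc}(z)$. A cell $(\beta,v)$ is *recorded* if $v$ appears in bucket $\beta$ of $x$.

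**Decoding.** The decoder acts on *list systems* $X=(X_1,\dots,X_{N'})$, where each $X_u$ is a subset of $\mathbb Z_{q'}$. A cell $(\beta,v)$ is *lit* if $v\in X_u$ for some coordinate $u$ of $\beta$. A probe is *lit* if all its cells are lit. Define
$$L_{j,\ell}=\{s:\text{some probe }(j,\ell,s,r)\text{ is lit}\},\qquad\operatorname{Dec}(X)_j=L_{j,1}+L_{j,2}.$$

**Proposition 4.1.** *For each $j$ and $a$, the predicate $a\in\operatorname{Dec}(X)_j$ is a monotone DNF formula in the variables $\mathbf I[v\in X_u]$. It has width at most $128$ and at most $w^{178}$ terms.*

*Proof.* A term specifies two shares with sum $a$, one probe for each share, and one coordinate for each of the $128$ cells of these probes. There are at most $qR^2w^{128}\le w^{178}$ choices. ∎

**The cost of a list system.** For a set $T$ of symbols, let $\kappa(T)$ be the minimum of $|A_1|+|A_2|$ over nonempty sets $A_1,A_2$ with $T\subseteq A_1+A_2$. Thus $\kappa(T)\geq2$, with equality when $|T|\le1$. For a list system $X$ and a string $x$ of the same length, define
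$$\operatorname{cost}(X,x)=\sum_{u:\,X_u\ne\{x_u\}}\kappa(X_u).$$
If $x$ and $\tilde x$ differ in at most $t$ coordinates, then
$$\operatorname{cost}(X,x)\le\operatorname{cost}(X,\tilde x)+2t.\tag{4.2}$$

### 4.2. Good layouts

Three more definitions are needed.

- Given a set of buckets, an index $j$ is *exposed* if, for some $\ell$ and $s$, more than $w^2$ of the probes $(j,\ell,s,r)$ meet a bucket in the set.
- A *description* is a family of sets $A_{u,1},A_{u,2}\subseteq\mathbb Z_{q'}$, $u\in[N']$, of total size at most $E$. It *covers* the cell $(\beta,v)$ if $v\in A_{u,1}+A_{u,2}$ for some coordinate $u$ of $\beta$.
- For an outcome of the encoding, a *false alarm* is a probe that is not planted but has at least $32$ recorded cells. Let $V_\ell$ be the number of false alarms on side $\ell$. Let $O_\ell$ be the number of indices $j$ with $\tau_j=1$ whose planted probe on side $\ell$ meets an overfull bucket. The *loss* of the outcome is
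$$|\{j:\tau_j>1\}|+O_1+O_2+V_1+V_2.$$

**Lemma 4.2.** *There is a layout with the following properties.*

(L1) *Each bucket is met by at most $w^{32}$ probes.*

(L2) *Every set of at most $D$ buckets exposes fewer than $d/2$ indices.*

(L3) *For every description, fewer than $E$ probes have $32$ or more covered cells.*

(L4) *For every $z$, the expected loss in encoding $z$ is at most $100N/w^2$.*

*Proof.* Choose all cells of all probes independently and uniformly from the appropriate table. Each side has $NqR\le Nw^{31}$ probes. We show that (L1)–(L3) fail with probability $o(1)$ as $m\to\infty$, and that (L4) fails with probability at most $1/5$.

*Property* (L1). The expected number of probes that meet a given bucket is at most $64Nw^{31}/B=w^{32}/8$. By the Chernoff bound, the number exceeds $w^{32}$ with probability at most $2^{-w^{32}}$. There are at most $m^2$ buckets.

*Property* (L2). Fix a set of at most $D$ buckets. A probe meets it with probability at most $64D/B\le w^{-126}$. For fixed $j,\ell,s$, the expected number of probes $(j,\ell,s,r)$ that meet it is therefore at most $1$. So $j$ is exposed with probability at most $2q\,2^{-w^2}$, independently for different $j$.

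Let $d'=\lceil d/2\rceil$, so that $D\le2\sqrt w\,d'$. A union bound over the sets of buckets and the sets of $d'$ indices bounds the failure probability by
$$m^{2D}\big(2qN\,2^{-w^2}\big)^{d'}\le\big(m^{4\sqrt w+2}\cdot2q\,2^{-w^2}\big)^{d'}=o(1).$$

*Property* (L3). A description is a subset, of size at most $E$, of a set with $2N'q'$ elements. The number of descriptions is thus at most $(2eN'q'/E)^E\le w^{14E}$.

For any $A_1,A_2\subseteq\mathbb Z_{q'}$,
$$|A_1+A_2|\le\min\{q',|A_1||A_2|\}\le\sqrt{q'|A_1||A_2|}\le\tfrac12\sqrt{q'}\,(|A_1|+|A_2|).$$
So a description covers at most $\sqrt{q'}E/2$ cells. A table has at least $Bq'/2$ cells. Hence a random cell is covered with probability at most $E/(B\sqrt{q'})\le w^{-2}$.

The expected number of probes with $32$ or more covered cells is then at most $2Nw^{31}\cdot2^{64}w^{-64}$. Since $E\ge N/w$, the Chernoff bound shows that this number reaches $E$ with probability at most
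$$(e\,2^{65}w^{-32})^E\le w^{-15E}.$$
A union bound over descriptions gives failure probability at most $w^{-E}$.

*Property* (L4). The quantities $O_\ell$ and $V_\ell$ depend only on the layout and on the planted probes on side $\ell$. By Lemma 3.2(iii), for a fixed layout the expected loss is the same for all $z$. It suffices, then, to fix $z$ and average over the layout as well. The choice of planted probes is independent of the layout.

By Lemma 3.2(ii), the first term of the loss has expectation at most $5N/w^2$. By the same bound and Markov's inequality, $\sum_j\tau_j\le2N$ except with probability $5/w^2$.

Fix planted probes with $\sum_j\tau_j\le2N$. Each table receives at most $128N$ copies, which go to independent random buckets. A given copy shares its bucket with at most $w/4$ others in expectation, so its bucket is overfull with probability at most $(e/4)^w$. Therefore
$$\mathbf E\,O_\ell\le5N/w^2+64N(e/4)^w\le6N/w^2.$$

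Finally, condition on the planted probes and their cells. This determines $x$. The cells of every other probe are still independent and uniform, and each is recorded with probability at most $w/(q'-1)\le w^{-4}$. Hence
$$\mathbf E\,V_\ell\le Nw^{31}\cdot2^{64}w^{-128}\le N/w^2.$$
The expected loss is at most $19N/w^2$ in total, and Markov's inequality completes the proof. ∎

From now on, we fix a layout with these four properties.

### 4.3. Privacy and robustness

The first lemma states that the encoding reduces degree from $D$ to $d$, up to a very small error.

**Lemma 4.3.** *Let $p\colon\mathbb Z_{q'}^{N'}\to[-1,1]$ have degree at most $D$. Then there is $P\colon\mathbb Z_q^N\to\mathbb R$ of degree less than $d$ with*
$$|\mathbf E\,p(\operatorname{Enc}(z))-P(z)|\le m^{-50D}\qquad\text{for all }z.$$

*Proof.* First suppose that $p$ depends on at most $D$ coordinates. Let $Q_j$ be the set of probes of $j$ that meet the buckets containing these coordinates. Then $p(\operatorname{Enc}(z))=H(S_1\cap Q_1,\dots,S_N\cap Q_N)$ for a fixed function $H$ with $|H|\le1$. Writing $\nu_{j,a}$ for the distribution of $S_j\cap Q_j$ when $z_j=a$, we have
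$$\mathbf E\,p(\operatorname{Enc}(z))=\Big\langle H,\ \bigotimes_{j=1}^N\nu_{j,z_j}\Big\rangle.$$

For every index $j$ that is not exposed, substitute $\nu_{j,z_j}=\nu_{j,0}+(\nu_{j,z_j}-\nu_{j,0})$, and multiply out. By Lemma 3.2(iv), each difference has $\ell_1$ norm at most $2^{-w}$.

By (L2), a term with fewer than $d/2$ differences depends on fewer than $d$ coordinates of $z$. Let $P$ be the sum of these terms. The other terms add up, in absolute value, to at most
$$\sum_{i\ge d/2}(N2^{-w})^i\le2^{-wd/4}.$$

For general $p$, apply this argument to each summand in Lemma 3.1(i). The total error is at most $m^{3D}2^{-wd/4}$. This is at most $m^{-50D}$ because $wd\ge\sqrt w\,D$. ∎

The second lemma states that decoding increases cost by only a constant factor.

**Lemma 4.4.** *For every $z$, the string $x=\operatorname{Enc}(z)$ has the following property with probability at least $1-m^{-51D}$: every list system $X$ with $\operatorname{cost}(X,x)\le E$ satisfies $\operatorname{cost}(\operatorname{Dec}(X),z)\le10E$.*

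*Proof.* The loss is a function of $N$ independent runs of the procedure in Lemma 3.2. Changing one run affects only the buckets met by its old and new planted probes, of which there are at most $512w^{16}$. By (L1), at most $512w^{48}$ probes meet these buckets. So the loss changes by at most $w^{49}$. By (L4) and McDiarmid's inequality,
$$\Pr[\text{loss}>N/w]\le\exp\big(-N/(2w^{100})\big)\le m^{-51D}.$$

Fix an outcome with loss at most $N/w\le E$, and let $\operatorname{cost}(X,x)\le E$. Put $W=\{u:X_u\ne\{x_u\}\}$, so that $|W|\le E/2$. The sets that attain $\kappa(X_u)$ for $u\in W$ form a description. Every lit cell is either recorded or covered by this description.

Call a probe *stray* if it is lit but not planted. A stray probe is a false alarm or has at least $32$ covered cells. By (L3), there are at most $2E$ stray probes.

Call an index $j$ *damaged* if any of the following holds:

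- $\tau_j>1$;
- one of its planted probes meets an overfull bucket;
- a copy sent by one of its planted probes is stored at a coordinate in $W$.

Each coordinate stores at most one copy, so at most $E+E/2\le2E$ indices are damaged.

Suppose that $j$ is undamaged and has no stray probes. Its two planted probes are then lit, and no others are. By Lemma 3.2(i),
$$\operatorname{Dec}(X)_j=\{s_{j,1}+s_{j,2}\}=\{z_j\}.$$

At most $4E$ indices remain. For each of them, $L_{j,\ell}$ contains only $s_{j,\ell}$ and the shares of stray probes of $j$. Thus $\kappa(\operatorname{Dec}(X)_j)$ is at most $2$ plus the number of stray probes of $j$. Summing gives $\operatorname{cost}(\operatorname{Dec}(X),z)\le8E+2E$. ∎

### 4.4. Hardness amplification

Let $m=2^{128\lambda_0}$ for a large integer $\lambda_0$. Define
$$\lambda_{i+1}=\lambda_i-\lfloor\lambda_i/256\rfloor,$$
and let $h$ be the least index with $\lambda_h<10^4\log\log m$. For $i<h$ we have $\lambda_i/2\le\lambda_{i+1}\le(1-\frac1{512})\lambda_i$. Consequently,
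$$\lambda_i\le2^{-i/512}\lambda_0\quad(0\le i\le h),\qquad h\le512\log\log m.\tag{4.3}$$
For $0\le i\le h$, put
$$w_i=2^{\lambda_i},\qquad q_i=w_i^{12},\qquad N_i=2^{10i}m,\qquad d_i=m/w_i^{128},\qquad E_i=2^{-5i-1}m.$$

For each $i<h$, we apply Sections 4.1–4.3 with
$$(w,N,q,q',d,D,E)=(w_i,N_i,q_i,q_{i+1},d_i,d_{i+1},2E_{i+1}).$$
The requirements (4.1) follow from three observations:

- $2^{128}\le d_{i+1}/d_i\le\sqrt{w_i}$;
- $N_h\le m(\log m)^{5120}$;
- $2^{15i+5}\le(\log m)^{10^4}\le w_i$, which gives $N_i/w_i\le2E_{i+1}$.

Denote the resulting maps by $\operatorname{Enc}_i$ and $\operatorname{Dec}_i$. Put $\operatorname{Dec}_{<i}=\operatorname{Dec}_0\circ\cdots\circ\operatorname{Dec}_{i-1}$, with $\operatorname{Dec}_{<0}$ the identity.

For a bit $b$, let $Y_{i,b}$ be the set of strings $z\in\mathbb Z_{q_i}^{N_i}$ that decode robustly to $b$, in the sense that for every list system $Z$,
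$$\operatorname{cost}(Z,z)\le E_i\quad\Longrightarrow\quad\operatorname{cost}(\operatorname{Dec}_{<i}(Z),b^m)\le m/2.$$
For a real function $p$ on $\mathbb Z_{q_i}^{N_i}$, its *sign error* $\operatorname{err}_i(p)$ is the least $\eta\ge0$ such that $p\ge-\eta$ on $Y_{i,0}$ and $p\le\eta$ on $Y_{i,1}$.

**Theorem 4.5.** *Let $0\le i\le h$. The sets $Y_{i,0}$ and $Y_{i,1}$ are nonempty, and every $p\colon\mathbb Z_{q_i}^{N_i}\to\mathbb R$ of degree less than $d_i$ satisfies*
$$\|p\|_\infty\le m^{10d_i}\operatorname{err}_i(p).$$

*Proof.* We use induction on $i$. For $i=0$, we have $b^m\in Y_{0,b}$. Since $d_0=1$, the function $p$ is constant, and $\|p\|_\infty=\operatorname{err}_0(p)$.

Assume the claim for some $i<h$. Write $D=d_{i+1}$, $K=m^{10d_i}$, and $\varepsilon=m^{-50D}$. Note that $K\le m^D$. For a string $z$, let $x=\operatorname{Enc}_i(z)$ and $\tilde x=\operatorname{noise}(x)$.

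*Step 1: Robust strings stay robust.* Let $z\in Y_{i,b}$. The expected number of coordinates changed by the noise is at most $1$, whereas $E_{i+1}/2\ge Dw_i^{126}/4$. By the Chernoff bound, $x$ and $\tilde x$ differ in at most $E_{i+1}/2$ coordinates, except with probability $m^{-51D}$.

Suppose that this holds, together with the conclusion of Lemma 4.4. If $\operatorname{cost}(X,\tilde x)\le E_{i+1}$, then (4.2) gives $\operatorname{cost}(X,x)\le2E_{i+1}$, and hence
$$\operatorname{cost}(\operatorname{Dec}_i(X),z)\le20E_{i+1}\le E_i.$$
Since $z\in Y_{i,b}$, it follows that $\tilde x\in Y_{i+1,b}$. Thus
$$\Pr[\tilde x\in Y_{i+1,b}]\ge1-\varepsilon\qquad(z\in Y_{i,b}).\tag{4.4}$$
In particular, $Y_{i+1,b}$ is nonempty.

*Step 2: Averaging.* Let $p$ have degree less than $D$, with $\|p\|_\infty=1$. Put $\eta=\operatorname{err}_{i+1}(p)$ and $\bar p(z)=\mathbf E\,p(\tilde x)$. By (4.4), $\operatorname{err}_i(\bar p)\le\eta+\varepsilon$.

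Averaging over the noise increases neither the degree nor the norm. So Lemma 4.3 gives a function $P$ of degree less than $d_i$ with $\|\bar p-P\|_\infty\le\varepsilon$. Applying the inductive hypothesis to $P$ yields
$$\|\bar p\|_\infty\le K(\eta+2\varepsilon)+\varepsilon.$$

*Step 3: Interpolation.* Fix $z\in Y_{i,0}$. By (4.4), the negative part of $p(\tilde x)$ has expectation at most $\eta+\varepsilon$. Therefore
$$\mathbf E|p(\tilde x)|\le\bar p(z)+2(\eta+\varepsilon)\le3K\eta+5K\varepsilon.$$
Apply Lemma 3.1(ii) for each outcome $x$ and average. This gives
$$1\le m^{6D}(3K\eta+5K\varepsilon)\le3m^{7D}\eta+\tfrac12.$$
Hence $\eta\ge m^{-10D}$, as required. ∎

We now pass to Boolean functions. Write each symbol of $\mathbb Z_{q_i}$ in binary, so that $\mathbb Z_{q_i}^{N_i}$ is identified with $\{0,1\}^{n_i}$, where $n_i=12\lambda_iN_i$. Given a string $z$, let $Z$ be the result of applying $\operatorname{Dec}_{<i}$ to the list system of singletons $\{z_u\}$. Define
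$$f_i(z)=\operatorname{AM}_m\big(\mathbf I[1\in Z_1],\dots,\mathbf I[1\in Z_m]\big).$$
If $z\in Y_{i,b}$, then $Z_j=\{b\}$ for all but at most $m/4$ indices $j$, and so $f_i(z)=b$.

**Corollary 4.6.** *For $0\le i\le h$, there is a probability distribution $\mu$ on $\{0,1\}^{n_i}$ with*
$$\operatorname{orth}((-1)^{f_i}\mu)\ge d_i,\qquad\mu\ge\tfrac12m^{-10d_i}\,2^{-n_i}\ \text{ everywhere}.$$

*Proof.* Put $K=m^{10d_i}$ and $\sigma=(-1)^{f_i}$, and let $\upsilon$ be the uniform distribution. A polynomial $p$ of degree less than $d_i$ in the bits also has degree less than $d_i$ in the symbols. By Theorem 4.5, it satisfies
$$\|p\|_\infty\le K\max\{0,\max_z(-\sigma(z)p(z))\}.\tag{4.5}$$

On the space of these polynomials, consider the linear functionals $p\mapsto\langle\sigma\nu,p\rangle$ with $\nu\ge0$ and $\|\nu\|_1\le K$. They form a compact convex set. We claim that it contains the functional $p\mapsto-\langle\sigma\upsilon,p\rangle$.

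If not, some $p$ satisfies $\langle\sigma\nu,p\rangle>-\langle\sigma\upsilon,p\rangle$ for all such $\nu$. Minimizing over $\nu$ shows that the right-hand side of (4.5) is less than $\langle\sigma\upsilon,p\rangle\le\|p\|_\infty$, a contradiction.

Thus $\operatorname{orth}(\sigma(\upsilon+\nu))\ge d_i$ for some such $\nu$. Take $\mu=(\upsilon+\nu)/(1+\|\nu\|_1)$. ∎

### 4.5. Circuit complexity

**Lemma 4.7.** *Let $0\le i\le h$, and let $s\ge2$ and $t\ge0$ be integers with $(s-1)2^t\ge i$. Then $f_i$ has a circuit of depth $O(t+1)$ and size $m^{O(2^{7s})}$, where the implied constants are absolute.*

*Proof.* The variables $\mathbf I[v=z_u]$ are conjunctions of literals, and $\operatorname{AM}_m$ has constant depth and polynomial size. It remains to compute $\operatorname{Dec}_{<i}$.

Consider $r$ consecutive decoders $\operatorname{Dec}_j,\dots,\operatorname{Dec}_{j+r-1}$. Substitute the formulas of Proposition 4.1 into one another and multiply out. After $e$ decoders have been used, the width is at most $128^e$. The next substitution multiplies the number of terms by at most $(w_j^{178})^{128^e}$. So each output of the composition is a DNF formula with at most $w_j^{178\cdot2^{7r}}$ terms.

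Take $r=s+\lfloor j/4096\rfloor$. By (4.3), the logarithm of the number of terms is at most
$$178\cdot2^{7s}\cdot2^{7j/4096}\cdot2^{-j/512}\lambda_0\le2\cdot2^{7s}\log m.$$
There are $N_jq_j\le m^3$ outputs. This group of decoders therefore has a circuit of depth $2$ and size $m^{O(2^{7s})}$.

Form consecutive groups starting at $j_0=0$ and at
$$j_{e+1}=j_e+s+\lfloor j_e/4096\rfloor\ge(1+2^{-12})j_e+s-1,$$
truncating the last group at $i$. Then $j_{1+4096t}\ge(s-1)2^t\ge i$. Hence $O(t+1)$ groups suffice. ∎

We record the outcome of the full iteration.

**Theorem 4.8.** *There is an absolute constant $c$ such that for all large $n$, there are a function $f\colon\{0,1\}^M\to\{0,1\}$ and a probability distribution $\mu$ on $\{0,1\}^M$ with*
$$M\le\frac n{8\log^2n},\qquad\mu\ge4^{-M}\ \text{ everywhere},\qquad\operatorname{orth}((-1)^f\mu)\ge\frac n{\log^cn}.$$
*For every $k\geq1$, the function $f$ has a circuit with depth and size as in (1.1).*

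*Proof.* Take $f=f_h$ and $M=n_h$. Since $5000\log\log m\le\lambda_h<10^4\log\log m$, we have
$$m\le n_h\le m(\log m)^{O(1)},\qquad m/(\log m)^{O(1)}\le d_h\le m/\log^2m.$$
In particular, $2m^{10d_h}\le2^{M}$.

The admissible values of $m$ form a geometric progression. We can therefore choose $m=n/(\log n)^{O(1)}$ so that $M\le n/(8\log^2n)$. Corollary 4.6 now provides $\mu$.

For the circuit, apply Lemma 4.7 with $s=1+\lceil2^{-k-4}\log\log m\rceil$ and $t=k+13$. Then $(s-1)2^t\ge512\log\log m\ge h$, and $2^{7s}\le2^{14}(\log m)^{2^{-k}}$. ∎

### 4.6. Threshold degree $n/2-o(n)$

*Proof of Theorem 1.1.* Let $f,\mu,M,c$ be as in Theorem 4.8. Put
$$\delta=1/\log n,\qquad d=n/\log^cn,\qquad L=\log^{c+3}n.$$
Choose vectors $a_1,\dots,a_M\in\mathbb F_2^n$ at random, with each entry equal to $1$ independently with probability $L/n$. With probability $1-o(1)$, each of them has weight at most $2L$.

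Let $U\subseteq[M]$ with $|U|\ge d$. The entries of $a_U=\sum_{j\in U}a_j$ are independent, and each equals $1$ with probability
$$\tfrac12\big(1-(1-2L/n)^{|U|}\big)\ge\tfrac12-\tfrac\delta2.$$
By Hoeffding's inequality, $a_U$ has weight less than $(\frac12-\delta)n$ with probability at most $e^{-\delta^2n/2}$. There are at most $2^M\le2^{\delta^2n/8}$ sets $U$. We can therefore fix vectors of weight at most $2L$ such that $a_U$ has weight at least $(\frac12-\delta)n$ whenever $|U|\ge d$.

Define $F_n(y)=f(\langle a_1,y\rangle,\dots,\langle a_M,y\rangle)$, with inner products over $\mathbb F_2$. Each input to $f$ is a parity of polylogarithmically many bits, so the family is shallow.

Put $\psi=(-1)^f\mu$ and
$$\Psi(y)=\psi(\langle a_1,y\rangle,\dots,\langle a_M,y\rangle)=\sum_{|U|\ge d}\hat\psi(U)(-1)^{\langle a_U,y\rangle}.$$
Then $(-1)^{F_n}\Psi>0$ everywhere, and $\operatorname{orth}\Psi\ge(\frac12-\delta)n$. ∎

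For Corollary 1.5, share the bit $b$ by sampling from $|\Psi|$ conditioned on $F_n=b$.

## 5. The sign-rank of shallow circuits

### 5.1. Composition with bilinear forms

The passage from a smooth dual polynomial to sign-rank by way of Forster's bound follows [RS10, SW19]. We use it with gadgets that may share variables.

**Lemma 5.1.** *Let $f\colon\{0,1\}^M\to\{0,1\}$. Let $\mu$ be a probability distribution with $\operatorname{orth}((-1)^f\mu)\ge d$ and $\mu\ge\gamma2^{-M}$ everywhere, where $\gamma>0$. Given matrices $B_1,\dots,B_M\in\mathbb F_2^{n\times n}$, put $B_U=\sum_{j\in U}B_j$ and*
$$G(x,y)=f(x^{\mathsf T}B_1y,\dots,x^{\mathsf T}B_My),\qquad\Theta=\sum_{|U|\ge d}2^{-\operatorname{rk}(B_U)/2}.$$
*Then $\operatorname{rk}_\pm(G)\ge\gamma/\Theta$ and $\operatorname{disc}(G)\le\Theta/\gamma$.*

*Proof.* Put $\psi=(-1)^f\mu$ and consider the matrix
$$\Phi_{xy}=\psi(x^{\mathsf T}B_1y,\dots,x^{\mathsf T}B_My)=\sum_{|U|\ge d}\hat\psi(U)(-1)^{x^{\mathsf T}B_Uy}.$$
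It has sign pattern $(-1)^G$, and its entries have absolute value at least $\gamma2^{-M}$.

If $B_U$ has rank $r$, then $[(-1)^{x^{\mathsf T}B_Uy}]$ is a Hadamard matrix of order $2^r$ with each row and column repeated $2^{n-r}$ times. Its spectral norm is $2^{n-r/2}$. Since $|\hat\psi(U)|\le2^{-M}$, we obtain $\|\Phi\|\le2^{n-M}\Theta$. Fact 2.2 now gives the bound on sign-rank.

For discrepancy, use the distribution proportional to $|\Phi_{xy}|$. The sum of $\Phi$ over any rectangle is at most $2^n\|\Phi\|$ in absolute value, whereas $\sum_{x,y}|\Phi_{xy}|\ge4^n\gamma2^{-M}$. ∎

### 5.2. Sign-rank and discrepancy with exponent $n/2$

*Proof of Theorem 1.2.* Keep $f,\mu,M,\delta,d,L$ from Section 4.6. Choose $B_1,\dots,B_M$ at random, with each entry equal to $1$ independently with probability $L/n^2$. With probability $1-o(1)$, each matrix has at most $2L$ nonzero entries.

Fix $U$ with $|U|\ge d$. The entries of $B_U$ are independent, and each equals $1$ with the same probability $\theta$, where
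$$\frac12\ \ge\ \theta\ \ge\ \frac{1-e^{-2Ld/n^2}}2\ \ge\ \frac{\log^3n}{2n}.$$
A subspace of codimension $r$ has $r$ coordinates that are determined by the others. A row of $B_U$ therefore lies in any given such subspace with probability at most $(1-\theta)^r$.

Suppose that $\operatorname{rk}B_U<(1-\delta)n$. Then more than $\delta n$ rows lie in the span of the rows before them, and each of these spans has codimension more than $\delta n$. Exposing the rows in order and taking a union bound over the set of such rows gives
$$\Pr[\operatorname{rk}B_U<(1-\delta)n]\le2^n(1-\theta)^{\delta^2n^2}\le2^ne^{-(n\log n)/2}\le4^{-n}.$$
We can thus fix matrices with at most $2L$ nonzero entries each, such that $\operatorname{rk}B_U\ge(1-\delta)n$ whenever $|U|\ge d$.

Let $G_n$ be the function in Lemma 5.1. Each input to $f$ is a parity of at most $2L$ conjunctions of two bits, so the family is shallow. We have $\gamma=2^{-M}$ and $\Theta\le2^{M-(1-\delta)n/2}$. Since $2M\le\delta n/2$,
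$$\gamma/\Theta\ge2^{(1-\delta)n/2-2M}\ge2^{n/2-\delta n}.$$
Lemma 5.1 completes the proof. ∎

### 5.3. The bounds for AC⁰

*Proof of Theorem 1.3.* Fix $\epsilon$ and put $i=\lceil512\log(2/\epsilon)\rceil$. Since $\lambda_{j+1}\ge\lambda_j/2$ for all $j$, we have $i\le h$ for all large $m$. By (4.3),
$$d_i\ge m^{1-\epsilon/2},\qquad n_i=O_\epsilon(m\log m).$$
Apply Lemma 4.7 with $s=2$ and $t=\lceil\log i\rceil$. This gives a circuit for $f_i$ of depth $O(\log\log(1/\epsilon))$ and size $m^{O(1)}$, with an absolute constant in the exponent. By Corollary 4.6, $\deg_\pm(f_i)\ge d_i=\Omega(n_i^{1-\epsilon})$.

For sign-rank, let $n=28n_i\log m$. Split the $n$ coordinates into $n_i$ blocks of size $28\log m$, and let $B_j$ be the diagonal matrix that indicates the $j$th block. Then $\operatorname{rk}B_U=28|U|\log m$. Since $n_i\le m^2$, Lemma 5.1 applies with
$$\gamma=\tfrac12m^{-10d_i},\qquad\Theta\le\sum_{r\ge d_i}(n_im^{-14})^r\le2m^{-12d_i}.$$
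The resulting function has sign-rank at least $m^{2d_i}/4=\exp(\Omega(n^{1-\epsilon}))$. The bilinear forms add a constant to the depth and a fixed polynomial to the size.

Consecutive admissible values of $m$ differ by a constant factor. Padding with unused variables therefore extends both bounds to all input lengths. ∎

## References

[Ajt83] M. Ajtai. $\Sigma^1_1$-formulae on finite structures. *Ann. Pure Appl. Logic* 24, 1983.

[BFS86] L. Babai, P. Frankl, and J. Simon. Complexity classes in communication complexity theory. *FOCS*, 1986.

[BIVW16] A. Bogdanov, Y. Ishai, E. Viola, and C. Williamson. Bounded indistinguishability and the complexity of recovering secrets. *CRYPTO*, 2016.

[Blo70] B. H. Bloom. Space/time trade-offs in hash coding with allowable errors. *Commun. ACM* 13, 1970.

[BŠ13] A. Belovs and R. Špalek. Adversary lower bound for the $k$-sum problem. *ITCS*, 2013.

[BT17] M. Bun and J. Thaler. A nearly optimal lower bound on the approximate degree of AC⁰. *FOCS*, 2017.

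[BT19] M. Bun and J. Thaler. The large-error approximate degree of AC⁰. *RANDOM*, 2019.

[CIL17] K. Cheng, Y. Ishai, and X. Li. Near-optimal secret sharing and error correcting codes in AC⁰. *TCC*, 2017.

[FKL+01] J. Forster, M. Krause, S. V. Lokam, R. Mubarakzjanov, N. Schmitt, and H. U. Simon. Relations between communication complexity, linear arrangements, and computational complexity. *FSTTCS*, 2001.

[For02] J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. Syst. Sci.* 65, 2002.

[KS04] A. R. Klivans and R. A. Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. *J. Comput. Syst. Sci.* 68, 2004.

[McD89] C. McDiarmid. On the method of bounded differences. *Surveys in Combinatorics*, 1989.

[MP69] M. Minsky and S. Papert. *Perceptrons*. MIT Press, 1969.

[OS08] R. O'Donnell and R. A. Servedio. Extremal properties of polynomial threshold functions. *J. Comput. Syst. Sci.* 74, 2008.

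[PP26] S. Pednekar and S. Podder. A general composition theorem for approximate degree. arXiv:2609.30139, 2026.

[PS86] R. Paturi and J. Simon. Probabilistic communication complexity. *J. Comput. Syst. Sci.* 33, 1986.

[RS10] A. A. Razborov and A. A. Sherstov. The sign-rank of AC⁰. *SIAM J. Comput.* 39, 2010.

[She13] A. A. Sherstov. Making polynomials robust to noise. *Theory of Computing* 9, 2013.

[She15] A. A. Sherstov. The power of asymmetry in constant-depth circuits. *FOCS*, 2015.

[She22] A. A. Sherstov. The approximate degree of DNF and CNF formulas. *STOC*, 2022; arXiv:2209.01584.

[Sie04] A. Siegel. On universal classes of extremely random constant-time hash functions. *SIAM J. Comput.* 33, 2004.

[Špa08] R. Špalek. A dual polynomial for OR. arXiv:0803.4516, 2008.

[SW19] A. A. Sherstov and P. Wu. Near-optimal lower bounds on the threshold degree and sign-rank of AC⁰. *STOC*, 2019.
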